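# Soliton Resolution for the Maxwell–Bloch Equations with Inhomogeneous Broadening and an Arbitrary Input Pulse of Finite Energy

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the initial-boundary value problem for the Maxwell–Bloch equations which describes a light pulse entering a two-level absorber. For every square integrable input and every positive continuous line shape, we prove that the field converges in $L^2$, as $t\to\infty$, to an explicit multisoliton. No assumption is made on the eigenvalues or the spectral singularities. For a much wider class of lines, including the box line and the sharp line, we decompose the field at a large distance into multisolitons and a locally vanishing remainder, whose energy we compute exactly. We also find pulses without solitons which cross an absorber of any length with an arbitrarily small relative loss of energy.

## 1 Introduction

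We study the Maxwell–Bloch (MB) equations
$$
\mathcal E_t+\mathcal E_x=\int_{\mathbb R}\rho(t,x,s)\,dn(s),\qquad \rho_t+2i\lambda\rho=\mathcal N\mathcal E,\qquad \mathcal N_t=-\tfrac12(\overline{\mathcal E}\rho+\mathcal E\overline\rho)\tag{1.1}
$$
for $t,x>0$, with the conditions
$$
\mathcal E(0,x)=0,\quad \rho(0,x,\lambda)=0,\quad \mathcal N(0,x,\lambda)=-1,\qquad \mathcal E(\cdot,0)=\mathcal E_{\rm in}\in L^2(\mathbb R_+)\setminus\{0\}.\tag{1.2}
$$
Here $\mathcal E$ is the field envelope, and $\rho$, $\mathcal N$ are the polarization and the inversion of the atoms with detuning $\lambda$. The line shape $n$ is a probability measure. We write $n_{\rm ac}(\lambda)$ for its density and $n_{\rm s}$ for its singular part.

McCall and Hahn [20] discovered that a strong pulse in such a medium loses part of its energy and becomes a train of $2\pi$ pulses, which then propagate without loss; see also Lamb [17]. Ablowitz, Kaup and Newell [2] explained this self-induced transparency by the inverse scattering transform: the eigenvalues produce solitons, while the reflection coefficient is damped (see also [10, 13]). Their explanation presupposes fast decay and generic scattering data. However, even a Schwartz potential can have infinitely many eigenvalues and spectral singularities [23].

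Filipkovska [8] constructed a Riemann–Hilbert (RH) problem for (1.1) with a general broadening and a periodic input, as a basis for asymptotic analysis. Biondini, Prinari and Zhang [5] proved well-posedness in a weighted Sobolev space for the Lorentzian line and discussed the asymptotic states. The rigorous asymptotic results known to us concern the sharp line: periodic pumping [9], pulses without solitons [19], the amplifier [16] and pure multisolitons [18]. The rigorous study of long distances in a broadened medium is raised as an open question in [1]. We answer it for all inputs of finite energy.

Put $\tau=t-x$ and $q(\tau,x)=\frac12\mathcal E(\tau+x,x)$. By causality, $q=0$ for $\tau<0$. From now on $\partial_x$ is taken at fixed $\tau$. The first equation of the Ablowitz–Kaup–Newell–Segur (AKNS) system is
$$
W_\tau=-(iz\sigma_3+H)W,\qquad H=\begin{pmatrix}0&q\\-\bar q&0\end{pmatrix},\qquad \sigma_3=\operatorname{diag}(1,-1),\qquad z=\lambda+iy.\tag{1.3}
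$$
The line shape enters through the functions
$$
\omega(z)=\frac14\int\frac{dn(s)}{s-z},\qquad c(z)=\frac14\int\frac{dn(s)}{|s-z|^2},\qquad \theta=\tau z-x\omega(z).\tag{1.4}
$$
Here $\theta$ is the phase function of [8]. The function $c$ is lower semicontinuous on $\mathbb C_+\cup\mathbb R$, with values in $(0,\infty]$. In $\mathbb C_+$,
$$
\operatorname{Im}\omega=yc,\qquad |\omega'|\le c,\qquad \operatorname{Im}\theta=y(\tau-xc).\tag{1.5}
$$
We shall use one of the following two conditions:
$$
\text{for a.e. }\lambda\in\mathbb R,\text{ either }n_{\rm ac}(\lambda)>0\text{ or }c(\lambda)<\infty;\tag{1.6}
$$
$$
n_{\rm ac}\text{ is bounded away from zero on bounded intervals.}\tag{1.7}
$$
Condition (1.6) is known from the work of Simon and Wolff [22]. It holds whenever $n_{\rm ac}>0$ Lebesgue a.e. on the support of $n$, for example for the box line and for sharp lines. The stronger condition (1.7) holds for the Lorentz, Gauss and Voigt lines. Neither requires smoothness.

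Our results hold for **every** $\mathcal E_{\rm in}\in L^2(\mathbb R_+)$.

1. Under (1.7), there is an explicit multisoliton $\mathcal E_{\rm sol}$, possibly of infinite order, such that
$$
\lim_{t\to\infty}\|\mathcal E(t,\cdot)-\mathcal E_{\rm sol}(t,\cdot)\|_{L^2(\mathbb R_+)}=0
$$
(Theorem 5.3).
2. Under (1.6), the signal received at a distance $x\to\infty$ is a sum of multisolitons and a remainder which tends to zero in the uniformly local $L^2$ norm (Theorems 5.1 and 5.2).
3. The limiting energy of this remainder is given by the part of the spectral measure of the input which is singular with respect to $n$. It can be almost the whole input energy, even for a Lorentzian line (Theorem 5.4). Thus the classical picture, in which only solitons are transmitted, has exceptions.

We do not use nonlinear steepest descent, which gives soliton resolution for the focusing nonlinear Schrödinger equation with generic decaying data [6]. Instead we classify all local limits of the solution. The idea that such limits should be reflectionless comes from Remling's theorem [21]. Concentration compactness was combined with the transmission coefficient by Killip and Visan [14]. The main new step is Theorem 4.3, which excludes limits with a singular inner factor. Its proof estimates the coefficient of the differential equation in $z$ satisfied by the RH solution, an object borrowed from isomonodromy theory [12]. We obtain no rates of convergence.

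The paper is organized as follows. Section 2 treats the basic solutions of the AKNS system, and Section 3 the multisolitons. Local limits are classified in Section 4. The main theorems are stated and proved in Section 5. Appendix A contains an estimate of the phase function.

We write $|\cdot|$ for the norms of vectors and matrices, and $\|\cdot\|$ for the $L^2(\mathbb R)$ norm or the mass of a measure. Also, $\|q\|_{\rm ul}=\sup_\tau\|q\|_{L^2(\tau,\tau+1)}$ and $E=\|q(\cdot,0)\|^2$.

## 2 Basic solutions of the AKNS system

### 2.1 Preliminaries

For a finite measure $\mu\ge0$ on $\mathbb R$ and points $z_k\in\mathbb C_+$ with $\sum\operatorname{Im}z_k<\infty$, put
$$
S_\mu(z)=\exp\Big(\frac i2\int\frac{d\mu(s)}{s-z}\Big),\qquad B(z)=\prod_k\frac{z-z_k}{z-\bar z_k}.
$$
In particular, $e^{2ix\omega}=S_{xn}$. Let $\mathcal G(z,\zeta)=\log|(z-\bar\zeta)/(z-\zeta)|$. For a finite measure $\nu\ge0$ on $\mathbb C_+\cup\mathbb R$, put
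$$
U^\nu(z)=\int K(z,\zeta)\,d\nu(\zeta),\qquad K(z,\zeta)=\frac{\mathcal G(z,\zeta)}{2\operatorname{Im}\zeta}\ \ (\zeta\in\mathbb C_+),\qquad K(z,s)=\frac y{|z-s|^2}\ \ (s\in\mathbb R).
$$
Then $-\log|BS_\mu|^2=U^\nu$ with $\nu=\mu+4\sum(\operatorname{Im}z_k)\delta_{z_k}$. We use the following classical facts [4, 11].

**(P1)** (Riesz–Herglotz.) A superharmonic function $V\ge0$ in $\mathbb C_+$ is uniquely a sum of a Green potential, a multiple of $y$, and $\int_{\mathbb R}K(z,s)\,d\nu_V(s)$. The *boundary measure* $\nu_V$ is additive and monotone in $V$. If $V(iy)=O(1/y)$ as $y\to\infty$, then $V=U^\nu$ and
$$
\|\nu\|=\lim_{Y\to\infty}\frac1Y\int_Y^{2Y}yV(iy)\,dy.
$$
If $\nu_j\to\nu$ vaguely with bounded masses, then $U^{\nu_j}\to U^\nu$ as distributions.

**(P2)** (Littlewood; Fatou–Naïm–Doob.) If $\nu_V=0$, then $V(s+iy)\to0$ as $y\to0$ for a.e. $s$. For any $V$ as in (P1) and any finite singular measure $\sigma$, we have, for $\sigma$-a.e. $s$,
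$$
\lim_{y\to0}U^\sigma(s+iy)=\infty,\qquad \liminf_{y\to0}\frac{V(s+iy)}{U^\sigma(s+iy)}\le\frac{d\nu_V}{d\sigma}(s).
$$
The right-hand side is the minimal fine limit of the quotient, and a vertical segment is not minimally thin [4, Chapter 9].

**(P3)** If uniformly bounded analytic functions converge pointwise in a Lipschitz domain, their boundary values converge weak-* in $L^\infty$ of arc length.

### 2.2 Jost solutions for square integrable potentials

For $q\in L^2(\mathbb R)$ and $z\in\mathbb C_+$, consider two rescaled forms of (1.3):
$$
\varphi_\tau=\begin{pmatrix}0&-q\\ \bar q&2iz\end{pmatrix}\varphi,\qquad \psi_\tau=\begin{pmatrix}-2iz&-q\\ \bar q&0\end{pmatrix}\psi.\tag{2.1}
$$
The next lemma is essentially known; compare [3, 15].

**Lemma 2.1.** *There are solutions of (2.1), analytic in $z\in\mathbb C_+$, with $\varphi(-\infty)=e_1$ and $\psi(+\infty)=e_2$. Any solution bounded at the same end is a multiple of the corresponding one. Put $a=a_q=\det(\varphi,\psi)$.*

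*(a) We have $\partial_\tau|\varphi|^2=-4y|\varphi_2|^2$, $\partial_\tau|\psi|^2=4y|\psi_1|^2$, $\varphi(+\infty)=ae_1$ and $\psi(-\infty)=ae_2$. Hence $|a|\le|\varphi|,|\psi|\le1$.*

*(b) $a=BS_\mu$, and $\|q\|^2=4\sum\operatorname{Im}z_k+\|\mu\|$.*

*(c) For each $\tau$, the functions $-\log|\varphi|$ and $-\log|\psi|$ have zero boundary measure. In particular, $|\varphi|=|\psi|=1$ a.e. on $\mathbb R$, and $\psi_1,\psi_2$ have no common inner factor.*

*Proof.* The equations
$$
\varphi_2(\tau)=\int_{-\infty}^\tau e^{2iz(\tau-\tau')}\bar q\varphi_1\,d\tau',\qquad \varphi_1(\tau)=1-\int_{-\infty}^\tau q\varphi_2\,d\tau'\tag{2.2}
$$
are solved by a Volterra series, because
$$
\iint_{\tau'<\tau}e^{-2y(\tau-\tau')}|q(\tau)q(\tau')|\,d\tau'd\tau\le\frac{\|q\|^2}{2y}.
$$
They show that $\varphi_2(\pm\infty)=0$. The function $\psi$ is constructed in the same way. The determinant of two solutions of either system is a multiple of $e^{\pm2iz\tau}$, which gives uniqueness. Part (a) follows by differentiation and from the constancy of $a$.

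Now (2.2) gives $|\varphi_1-1|\le\|q\|^2/2y$, and $2y\varphi_2(\cdot,iy)\to\bar q$ in $L^2$ as $y\to\infty$. By (a),
$$
\lim_{y\to\infty}y\big(1-|\varphi(\tau,iy)|^2\big)=\int_{-\infty}^\tau|q|^2,\qquad \tau\le+\infty.\tag{2.3}
$$
For $\tau=+\infty$, this and (P1) prove (b).

For $T<\tau$, we have $-\log|\varphi(\tau)|^2\le-\log|\varphi(T)|^2+4(\tau-T)y$. Thus the boundary measure of the left-hand side has mass at most $\int_{-\infty}^T|q|^2$. Letting $T\to-\infty$ proves (c) for $\varphi$. The proof for $\psi$ is symmetric. ∎

We call the points $z_k$, repeated according to multiplicity, the *eigenvalues* of $q$, and $\mu$ its *spectral measure*. We write $u=\varphi/|\varphi|$ and $v=\psi/|\psi|$.

**Lemma 2.2.** *Let $a_{q_j}=BS_{\mu_j}$, where $\mu_j\downarrow\mu_*$. Along a subsequence, $q_j\to Q\in L^2(\mathbb R)$ in $L^2_{\rm loc}$, and*
$$
\varphi_j\to f(z)\varphi_Q,\qquad \psi_j\to g(z)\psi_Q
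$$
*locally uniformly in $(\tau,z)$. Here $fga_Q=BS_{\mu_*}$, and the factors have the form $f=B_fS_{\mu_f}$, $g=B_gS_{\mu_g}$, $a_Q=B_QS_{\mu_Q}$.*

*Proof.* At $z=iY$ we have $\bar q_j\varphi_1=\partial_\tau\varphi_2+2Y\varphi_2$. The two terms on the right are orthogonal in the real scalar product of $L^2$. Hence
$$
\|\bar q_j\varphi_1-2Y\varphi_2\|^2\le\|q_j\|^2-Y\big(1-|a_{q_j}(iY)|^2\big).
$$
By Lemma 2.1(b) and $\mu_j\le\mu_1$, this tends to zero as $Y\to\infty$, uniformly in $j$. So the $q_j$ are uniformly approximated by bounded subsets of $H^1$, and they are precompact in $L^2_{\rm loc}$.

By Montel's theorem and (2.1), $\varphi_j$ and $\psi_j$ converge along a subsequence to bounded solutions with the potential $Q$. These are $f\varphi_Q$ and $g\psi_Q$, where $|f|,|g|\le1$ and $f,g\to1$ at $i\infty$. It remains to take determinants and apply (P1). ∎

### 2.3 Propagation of the spectral data

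Let $W$ solve (1.3) with $W|_{\tau=0}=I$. Then $\varphi=e^{iz\tau}We_1$ is entire in $z$. For real $s$, put $\Pi_s=\varphi(s)\varphi(s)^*$ and $\Pi_s^\perp=I-\Pi_s$. The last two equations of (1.1) give
$$
F:=\begin{pmatrix}\mathcal N&\rho\\ \bar\rho&-\mathcal N\end{pmatrix}=I-2\Pi_s.
$$
The problem therefore reduces to
$$
q_x=-\int\varphi_1(s)\overline{\varphi_2(s)}\,dn(s).\tag{2.4}
$$
Since $W$ is unitary for real $z$, the right-hand side is bounded by $1/2$ and is globally Lipschitz from $L^2(0,T)$ to $C[0,T]$. Thus (2.4) has a unique solution for all real $x$. It satisfies
$$
\partial_x\int_{-\infty}^\tau|q|^2=-p^2,\qquad p^2:=\int|\varphi_2(\tau,x,s)|^2\,dn(s)\le1.\tag{2.5}
$$
In particular, $\|q(\cdot,x)\|^2\le E$ for $x\ge0$.

Write $\psi(0,x,z)=(b_x,a_x)^T$, where the subscript is a label and not a derivative. For the input, put
$$
a=a_0=BS_\mu,\qquad b=b_0,\qquad r=b/a,
$$
and let $\sigma$ be the Lebesgue singular part of $\mu$. Lemma 2.1 shows that $b\not\equiv0$. Define
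$$
\chi=e^{-iz\tau}W\binom{be^{2ix\omega}}{a}=be^{-2i\theta}\varphi+a\,e^{-iz\tau}We_2.\tag{2.6}
$$
For generic rapidly decaying inputs, the following theorem is classical [2, 13].

**Theorem 2.3.** *For any $n$ and $x\ge0$, we have $b_x/a_x=re^{2ix\omega}$, $a_x=BS_{\mu_x}$ and $\chi=S_{\mu-\mu_x}\psi$, where*
$$
\mu_x=\frac1\pi\log\big(1+|r|^2e^{-\pi xn_{\rm ac}}\big)\,d\lambda+(\sigma-xn_{\rm s})_+.
$$
*The measures $\mu_x$ decrease to the part $\mu_\infty$ of $\mu$ which is singular with respect to $n$. Consequently,*
$$
\lim_{x\to\infty}\|q(\cdot,x)\|^2=4\sum\operatorname{Im}z_k+\|\mu_\infty\|.\tag{2.7}
$$

*Proof.* Put $G=\frac14\int F(s)(s-z)^{-1}dn(s)$. By (1.1), $W_x+iGW$ solves (1.3). Its value at $\tau=0$ is $-i\omega\sigma_3$. Hence $W_x=-iGW-i\omega W\sigma_3$, and
$$
\varphi_x=-\frac i2\int\frac{\Pi_s^\perp\varphi}{s-z}\,dn(s),\qquad \chi_x=\frac i2\int\frac{\Pi_s\chi}{s-z}\,dn(s).\tag{2.8}
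$$
It follows that
$$
\partial_x|\varphi|^2=y\int\frac{|\Pi_s^\perp\varphi|^2}{|s-z|^2}\,dn(s),\qquad \partial_x|\chi|^2=-y\int\frac{|\Pi_s\chi|^2}{|s-z|^2}\,dn(s).\tag{2.9}
$$
Since $\chi=\psi$ at $x=0$, we get $|\chi|\le1$. By Lemma 2.1, $\chi=D\psi$ for an analytic function $D(z)$ with $0<|D|\le1$. Thus $(bS_{xn},a)=D\,(b_x,a_x)$.

The density of $\mu_x$ is now found from $|a_x|^2+|b_x|^2=1$ on $\mathbb R$. Neither of the pairs $(b_x,a_x)$ and $(b,a)$ has a common inner factor, so the singular factor of $D$ is $S_{\min(\sigma,xn_{\rm s})}$. This gives $\mu_x$, and (2.7) follows from Lemma 2.1(b). ∎

The next lemma says that the part of the spectrum where $c$ is large arrives late.

**Lemma 2.4.** *Let $\tau,x>0$ and $-\log|\varphi(\tau,x,\cdot)|^2=U^\nu$. Then $\int c\,d\nu\le E\tau/x$.*

*Proof.* By Lemma 2.1(a),
$$
\lim_{y\to0}\frac{U^\nu(s+iy)}{4y}=\int_0^\tau|\varphi_2(\tau',x,s)|^2\,d\tau'.
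$$
Fatou's lemma and integration against $dn(s)$ give $\int c\,d\nu\le J(x):=\int_0^\tau p^2\,d\tau'$. By (2.9), $U^\nu$ is nonincreasing in $x$, and hence so is $J$. By (2.5), $xJ(x)\le\int_0^xJ\le E\tau$. ∎

## 3 Multisoliton solutions

We recall the dressing construction [7], allowing multiple eigenvalues (compare [15]). Fix $B$, and a function $\gamma$ which is analytic and nonzero near each $z_k$. Put $\beta=\gamma e^{-2i\theta}$, $\Theta_0=I$ and
$$
\Theta_N=\Big(I-\frac{2i\operatorname{Im}z_N}{z-\bar z_N}\mathsf P_N\Big)\Theta_{N-1},\qquad B_N=\det\Theta_N.
$$
Here $\mathsf P_N$ is the orthogonal projection onto the value at $z_N$ of $B_{N-1}^{-1}\Theta_{N-1}(-\beta,1)^T$. This vector is analytic near the $z_k$ by induction. It is nonzero because the adjugate of $\Theta_{N-1}$ maps it to $(-\beta,1)^T$. Define
$$
q_N=-4\sum_{k\le N}\operatorname{Im}z_k\,(\mathsf P_k)_{12},\qquad q_{\rm sol}=\lim_Nq_N,\qquad \mathcal E_{\rm sol}(t,x)=2q_{\rm sol}(t-x,x).\tag{3.1}
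$$

The vector $\Theta_Ne^{-i\theta\sigma_3}(-\gamma,1)^T$ is divisible by $B_N$, and this condition does not depend on $\tau,x$. The usual Liouville argument shows that the columns $\varphi$ and $\chi=\psi$ of $\Theta_N$ satisfy (2.1) and (2.8) with the potential $q_N$. Thus $q_N$ is the classical $N$-soliton solution, and it satisfies (2.4), (2.5) and (2.9). It decays exponentially in $\tau$, and $\Theta_N$ tends to $\operatorname{diag}(1,B_N)$ as $\tau\to-\infty$ and to $\operatorname{diag}(B_N,1)$ as $\tau\to+\infty$. Hence $a_{q_N}=B_N$.

Since $|\Theta_N-\Theta_{N-1}|\le2\operatorname{Im}z_N/y$, the limits $q_{\rm sol}$ and $\Theta=\lim\Theta_N$ are uniform in $(\tau,x)$. Therefore $q_{\rm sol}(\cdot,x)\in L^2$, the columns of $\Theta$ are its Jost solutions, and $a_{q_{\rm sol}}=B$.

We call $Q\in L^2(\mathbb R)$ a *multisoliton pulse* if its spectral measure is zero. By Lemma 2.1(c), the matrix $(\varphi_Q,\psi_Q)$ is then *inner*: it is bounded and analytic in $\mathbb C_+$, and unitary a.e. on $\mathbb R$.

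Let $\Phi$ be an analytic $2\times2$ matrix with $\det\Phi=B$, and let $z_k$ have multiplicity $m$. Denote by $\ker_k\Phi$ the space of vector germs $\xi$ at $z_k$, taken modulo $(z-z_k)^m$, such that $\Phi\xi\equiv0$. By the Smith normal form, its dimension is always $m$. Hence it depends continuously on $\Phi$. By construction,
$$
\ker_k\Theta=\{\xi:\ \xi_1+\gamma e^{-2i\theta}\xi_2\equiv0\}.\tag{3.2}
$$

**Lemma 3.1.** *Two inner matrices $\Phi,\tilde\Phi$ with determinant $B$, the limit $I$ at $i\infty$, and the same kernels coincide.*

*Proof.* The columns of $\operatorname{adj}\tilde\Phi$ lie in these kernels. Hence $\Phi\tilde\Phi^{-1}=B^{-1}\Phi\operatorname{adj}\tilde\Phi$ is analytic. It is bounded because $B$ is a Blaschke product. An inner matrix with determinant $1$ is constant. ∎

In particular, every multisoliton pulse has the form (3.1) with $x=0$: choose $\gamma$ so that $\psi_Q\equiv\gamma\varphi_Q$ modulo $a_Q$ at $\tau=0$.

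## 4 Local limits of the solution

Let $x_j\uparrow\infty$ and $\tau_j/x_j\to c_0\in[-\infty,\infty]$. By Lemma 2.2 and Theorem 2.3, we may pass to a subsequence such that, at the points $(\tau_j+\tau,x_j)$,
$$
q\to Q,\qquad \varphi\to f\varphi_Q,\qquad \chi\to g\psi_Q,\qquad fga_Q=a,\qquad \mu_f+\mu_Q\le\mu_\infty.\tag{4.1}
$$
Here $g$ includes the factor $S_{\mu-\mu_\infty}$. Our aim is to prove that $\mu_Q=0$.

**Lemma 4.1.** *If $c_0\le0$, then $Q=0$ and $f=1$. If $c_0<\infty$, then $\mu_f+\mu_Q$ vanishes on $\{c=\infty\}$.*

*Proof.* Apply Lemma 2.4 at $(\tau_j+\tau,x_j)$, noting that $\varphi=e_1$ at negative times. Let $j\to\infty$ and then $\tau\to\infty$. By (P1) and the lower semicontinuity of $c$, we get $-\log|fa_Q|^2=U^\nu$ with $\int c\,d\nu\le E\max(c_0,0)$. Both statements follow, since $c>0$ and $\nu|_{\mathbb R}=\mu_f+\mu_Q$. ∎

**Lemma 4.2.** *Let (1.6) hold and $c_0>0$. Then $\mu_Q$ is singular. If $c_0<\infty$, then $|f|=|a|$ a.e. on $\{c<c_0\}\cap\mathbb R$, and $|f|=1$ a.e. on the rest of $\mathbb R$.*

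*Proof.* Put $\xi^\perp=(-\bar\xi_2,\bar\xi_1)^T$. On $\mathbb R$, formula (2.6) reads
$$
\chi=be^{-2i\theta}\varphi+a\varphi^\perp.\tag{4.2}
$$
Suppose $c(s)>c_0$. Then $c\ge c_0+\delta$ in a half-disc centered at $s$. By (1.5), the functions $e^{-2i\theta}\varphi$, taken at $(\tau_j,x_j)$, are bounded there and tend to zero. By (P3), the weak limit of (4.2) is $g\psi_Q=a\bar f\varphi_Q^\perp$. Thus $|g|=|a||f|=|g||f|^2|a_Q|$, and $|f|=|a_Q|=1$ a.e. on $\{c>c_0\}$.

On $\{c<\infty\}$ the phase $\theta$ is real. Since $|a|^2+|b|^2=1$, equation (4.2) is equivalent there to
$$
\varphi=\bar be^{2i\theta}\chi-a\chi^\perp.
$$
If $c(s)<\infty$, then $c(z)\to c(s)$ nontangentially, by dominated convergence. By Egorov's theorem, almost all of $\{c<c_0\}$ is covered by countably many compact sets with the following property: $\sup c<c_0$ on the union of the truncated cones over the set. On these Lipschitz domains, $e^{2i\theta}\chi$ is bounded and tends to zero. Hence $f\varphi_Q=-a\bar g\psi_Q^\perp$, and $|g|=|a_Q|=1$ a.e. on $\{c<c_0\}$.

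If $c_0<\infty$, the remaining set $\{c=c_0\}$ is null by Lemma A.1. If $c_0=\infty$, then (1.6) gives $n_{\rm ac}>0$ a.e. on this set. The density of $\mu_\infty$ vanishes there, and $\mu_Q\le\mu_\infty$. ∎

**Theorem 4.3.** *Under (1.6), every limit $Q$ in (4.1) is a multisoliton pulse, possibly zero.*

*Proof.* By Lemma 4.1 we may assume $c_0>0$, so that $\tau_j\to\infty$. In Steps 1–3 we write $(\tau,x)=(\tau_j,x_j)$, and constants do not depend on $j$.

Let $B_*$ be the Blaschke factor of $ab$. The function $P=-\log|ab/B_*|$ is harmonic and nonnegative. The Schwarz–Pick and Harnack inequalities give
$$
|B'|\le\frac1{2y},\qquad \Big|B_*\frac{r'}r\Big|\le\frac{1+P}y.\tag{4.3}
$$
The analogue in $\mathbb C_+$ of the RH solution of [8] is
$$
M=(\varphi,\psi/a_x)=W\begin{pmatrix}1&re^{2ix\omega}\\0&1\end{pmatrix}e^{iz\tau\sigma_3},\qquad \det M=1.
$$
Differentiation in $z$ gives the identity on which the proof rests:
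$$
X:=M'M^{-1}+\Big(\frac{r'}{2r}-i\theta'\Big)M\sigma_3M^{-1}=W'W^{-1}+\Big(\frac{r'}{2r}+ix\omega'\Big)W\sigma_3W^{-1}.\tag{4.4}
$$
The first expression contains $1/a_x$. The second contains only the logarithmic derivative of $r$.

*Step 1: a bound from the second expression.* On the line $y=1/\tau$ we have $|W^{\pm1}|\le e$ and $|W'|\le e\tau$. By (4.3) and (1.5),
$$
|B_*X|\le C\tau(1+P+x\operatorname{Im}\omega)\tag{4.5}
$$
on this line. The second expression in (4.4) also shows that $B_*X$ is analytic in $\mathbb C_+$.

In the half-plane $y\ge1/2\tau$ we have $a_x\to1$ as $z\to\infty$. So the first expression shows that $B_*X$ has polynomial growth in $y\ge1/\tau$. The logarithm of the right-hand side of (4.5) is superharmonic and bounded below. By the Phragmén–Lindelöf principle, (4.5) holds whenever $\tau y\ge1$.

*Step 2: a bound from the first expression.* Put $h=-\log|\varphi(2\tau,x,\cdot)|^2$. We claim that
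$$
|B^2M|\le3e^{h/2}\qquad\text{if }\tau y\ge8P.\tag{4.6}
$$
Suppose first that $\log(1/|a_x|)>\tau y/4$. Since $\log(1/|a_x|)\le\log(1/|B|)+P$, we get $|a_x|\ge|B|^2$, and (4.6) follows. Otherwise, Lemma 2.1(a) gives
$$
\int_\tau^{2\tau}(|u_2|^2+|v_1|^2)\,d\tau'\le\frac1y\log\frac1{|a_x|}\le\frac\tau4.
$$
Hence $|\det(u,v)|\ge\frac12$ at some $\tau'\in[\tau,2\tau]$. By monotonicity, $|a_x|\ge\frac12|\varphi(2\tau)||\psi(\tau)|$. This again gives (4.6).

Now let $\tau y\ge\max(1,48P(z))$, and put $\tilde M=B^2M$. By Harnack's inequality, (4.6) holds on the disc of radius $y/2$ about $z$. The function $\log|\tilde M|$ is subharmonic, and $h\ge0$ is superharmonic. Poisson's formula therefore gives $|\tilde M|\le3e^{3h(z)/2}$ on the disc of radius $y/4$. Cauchy's estimate and the identity
$$
B^4M'M^{-1}=\tilde M'\operatorname{adj}\tilde M-2B^3B'I
$$
then give, at $z$,
$$
|B^4M'M^{-1}|\le C\tau e^{2h},\qquad |B^4M\sigma_3M^{-1}|\le9e^h.\tag{4.7}
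$$

*Step 3: the maximum principle.* Fix $L>1$, and put
$$
\mathcal X=\tau^{-1}B_*^5X,\qquad A=\{z\in\mathbb C_+:\ xc(z)\ge L\tau\}.
$$
Suppose $xc(z)\le L\tau$. Then $x\operatorname{Im}\omega\le L\tau y$ and $|\theta'|\le(1+L)\tau$. By (4.3), (4.5) and (4.7),
$$
|\mathcal X|\le\begin{cases}C_L(1+P),&1\le\tau y\le\max(1,48P),\\ C_Le^{2h},&\tau y\ge\max(1,48P).\end{cases}\tag{4.8}
$$

Let $w=\hat R_h^A$ be the balayage of $h$ onto $A$ [4]. It is nonnegative and superharmonic, and it is harmonic outside $A$. With each of its points, $A$ contains the vertical segment below that point. So $A$ is not thin at any of its points, and $w=h$ on $A$. Applying (4.8) on the boundary of $\{\tau y>1\}\setminus A$, and then the Phragmén–Lindelöf principle, we obtain
$$
\log|\mathcal X|\le C_L+\log(1+P)+2w\qquad\text{in }\{\tau y>1\}\setminus A.\tag{4.9}
$$

The function $w$ has small mass. Indeed, $A$ lies in a horizontal strip. Hence, uniformly for $\zeta\in A$ as $Y\to\infty$,
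$$
Y\mathcal G(\zeta,iY)\le(2+o(1))\operatorname{Im}\zeta\le(2+o(1))\frac x{L\tau}\operatorname{Im}\omega(\zeta).
$$
The right-hand side is positive and harmonic, so it dominates $Y\hat R^A_{\mathcal G(\cdot,iY)}(\zeta)$ for all $\zeta\in\mathbb C_+$. Balayage commutes with integration in the pole, and $\hat R^A_{\mathcal G(\cdot,z)}(\zeta)$ is symmetric in $z,\zeta$. Writing $h=U^\nu$ and using Lemma 2.4, we get
$$
\limsup_{Y\to\infty}Yw(iY)\le\frac x{L\tau}\int c\,d\nu\le\frac{2E}L.\tag{4.10}
$$

*Step 4: passage to the limit.* Put $\vartheta=z-\omega/c_0$, so that $\vartheta=z$ if $c_0=\infty$. Put $M_Q=(\varphi_Q,\psi_Q/a_Q)|_{\tau=0}$. Away from the zeros of $ab$, formulas (4.1) and (4.4) give
$$
\mathcal X\to-iB_*^5\vartheta'M_Q\sigma_3M_Q^{-1}.
$$
By (4.10) and (P1), a subsequence of the functions $w$ converges to some $U^{\tilde\nu}$ with $\|\tilde\nu\|\le2E/L$. The convergence is locally uniform in $\{c<Lc_0\}$, where these functions are eventually harmonic.

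The matrix $\frac12(I+M_Q\sigma_3M_Q^{-1})$ is the projection onto $\varphi_Q$ along $\psi_Q$. Its norm is $|\varphi_Q||\psi_Q|/|a_Q|$, and this does not exceed $|M_Q\sigma_3M_Q^{-1}|$. Hence (4.9) yields, in $\{c<Lc_0\}$,
$$
\tfrac12U^{\mu_Q}\le\log\frac1{|a_Q|}\le V+\log\frac1{|\vartheta'|},\tag{4.11}
$$
where
$$
V=C_L+\log(1+P)-\log\big(|B_*|^5|\varphi_Q||\psi_Q|\big)+2U^{\tilde\nu}.
$$
Only the last term of $V$ contributes to the singular part of its boundary measure. This follows from Lemma 2.1(c) and from $\log(1+P)\le\varepsilon P+C_\varepsilon$ for all $\varepsilon>0$.

Let $s\in\mathbb R$ and $c(s)\le Lc_0$. Then (4.11) holds on the vertical ray above $s$. We claim that, for $\mu_Q$-a.e. such $s$,
$$
\log^+\frac1{|\vartheta'(s+iy)|}=o\big(U^{\mu_Q}(s+iy)\big),\qquad y\to0.
$$
Recall that $\mu_Q$ is singular by Lemma 4.2. If $c_0=\infty$, then $\vartheta'=1$. If $c_0<\infty$ and $c(s)\ne c_0$, then $\vartheta'(s+iy)\to1-c(s)/c_0\ne0$. On $\{c=c_0\}$ the claim follows from Lemma A.1 and (P2).

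Divide (4.11) by $U^{\mu_Q}$ and apply (P2). We obtain $d\tilde\nu/d\mu_Q\ge\frac14$ at $\mu_Q$-a.e. point of $\{c\le Lc_0\}$. Therefore
$$
\mu_Q(\{c\le Lc_0\})\le8E/L.
$$
Let $L\to\infty$. If $c_0=\infty$, this gives $\mu_Q=0$. If $c_0<\infty$, it gives $\mu_Q(\{c<\infty\})=0$, and Lemma 4.1 completes the proof. ∎

## 5 Soliton resolution for the MB equations

Throughout this section, $\mathcal E_{\rm in}\in L^2(\mathbb R_+)$ is arbitrary.

**Theorem 5.1.** *Let (1.6) hold. Every sequence $x_j\to\infty$ has a subsequence with the following property. There are at most countably many nonzero multisoliton pulses $Q^l$, and times $\tau_j^l$ with $|\tau_j^l-\tau_j^{l'}|\to\infty$ for $l\ne l'$, such that the remainders*
$$
R_j^L=q(\cdot,x_j)-\sum_{l\le L}Q^l(\cdot-\tau_j^l)
$$
*satisfy*
$$
\lim_{L\to\infty}\limsup_{j\to\infty}\|R_j^L\|_{\rm ul}=0,\qquad \lim_{L\to\infty}\lim_{j\to\infty}\|R_j^L\|^2=\|\mu_\infty\|.\tag{5.1}
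$$
*The eigenvalues of all the $Q^l$ together are exactly those of the input, with multiplicities. If $z_k$ is an eigenvalue of $Q^l$, then $\tau_j^l=c(z_k)x_j+O(\log x_j)$.*

*Proof.* Start with $R_j^0=q(\cdot,x_j)$. Given $R_j^L$, pass to a subsequence on which $\|R_j^L\|_{\rm ul}$ converges, and stop if the limit is zero. Otherwise choose intervals $(\tau_j^{L+1},\tau_j^{L+1}+1)$ on which half of this norm is attained. Let $Q^{L+1}$ be a limit of $q(\tau_j^{L+1}+\cdot,x_j)$.

Since $R_j^L(\tau_j^l+\cdot)\to0$ in $L^2_{\rm loc}$ for $l\le L$, the times separate, and
$$
\|Q^{L+1}\|\ge\tfrac12\lim_j\|R_j^L\|_{\rm ul},\qquad \|R_j^L\|^2=\|q(\cdot,x_j)\|^2-\sum_{l\le L}\|Q^l\|^2+o(1).\tag{5.2}
$$
Thus $\sum\|Q^l\|^2\le E$, and a diagonal subsequence satisfies the first relation in (5.1). Each $Q^l$ is a multisoliton pulse by Theorem 4.3. Its eigenvalues are among the $z_k$ by (4.1).

We next show that no eigenvalue is lost. Let $\Gamma$ be a small circle about an eigenvalue $z_k$ of multiplicity $m$, with $|a|\ge\delta>0$ on $\Gamma$. As $\tau$ runs over $\mathbb R$, the winding number of $\varphi_1(\tau,x_j,\cdot)$ along $\Gamma$ changes from $0$ to $m$. It can change only when $\varphi_1=0$ at some point of $\Gamma$. At such a point, (2.2) gives
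$$
\delta\le|\varphi_2|\le\int_0^\infty e^{-2y\tau'}|q(\tau-\tau',x_j)|\,d\tau'.
$$
Take $L$, then $T$, then $j$ large. This inequality is then impossible outside the intervals $|\tau-\tau_j^l|<T$, $l\le L$. By (4.1) and Lemma 2.1(a), the change across the $l$-th interval is the winding number of $a_{Q^l}$. So the multiplicities of $z_k$ for the pulses $Q^l$ add up to $m$.

It follows that $\sum\|Q^l\|^2=4\sum\operatorname{Im}z_k$. With (2.7) and (5.2), this gives the second relation in (5.1).

Finally, put $d_j=\tau_j^l-c(z_k)x_j$. The derivatives of $e^{\mp2i\theta}$ of order less than $m$ at $z_k$ are
$$
O\big((x_j+|d_j|)^{m-1}e^{\pm2d_j\operatorname{Im}z_k}\big).
$$
By (2.6), $\chi\equiv be^{-2i\theta}\varphi$ modulo $(z-z_k)^m$, and $b(z_k)\ne0$. If $|d_j|/\log x_j\to\infty$ along a subsequence, then $f$ or $g$ vanishes to order $m$ at $z_k$. In that case $a_{Q^l}(z_k)\ne0$. ∎

From now on, $q_{\rm sol}$ is the multisoliton (3.1) built from the eigenvalues of the input and from
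$$
\gamma(z)=r(z)B(z)\exp\Big(i\int_{\{s\in\mathbb R:\ c(s)<c(z_k)\}}\frac{d\mu(s)}{s-z}\Big)\quad\text{near }z_k.\tag{5.3}
$$
Under (1.7) we have $c=\infty$ on $\mathbb R$, so that $\gamma=rB$.

**Theorem 5.2.** *Let (1.6) hold and $\sigma(\{c<\infty\})=0$. Both conditions are automatic under (1.7). Then, as $x\to\infty$,*
$$
\|q(\cdot,x)-q_{\rm sol}(\cdot,x)\|_{\rm ul}\to0,\qquad \|q(\cdot,x)-q_{\rm sol}(\cdot,x)\|^2\to\|\mu_\infty\|.
$$
*In particular, the convergence holds in $L^2$ if and only if $\mu$ is absolutely continuous with respect to $n$.*

*Proof.* Take any sequence as in (4.1). By Lemma 2.2 we may also assume that, at $(\tau_j+\tau,x_j)$, we have $q_{\rm sol}\to\tilde Q$ and $\Theta\to\tilde\Theta$, where $\tilde\Theta$ is inner. It suffices for the first assertion to prove $Q=\tilde Q$.

At the same points, put
$$
\Phi_j=\big(\varphi/S_{\mu_f},\ \chi/S_{\mu-\mu_f}\big),\qquad \det\Phi_j=B.
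$$
By Theorem 4.3, $\Phi_j$ tends to the inner matrix $\Phi=(B_f\varphi_Q,B_g\psi_Q)$. By (2.6), $\ker_k\Phi_j$ has the form (3.2) with $\gamma$ replaced by $rBS_{\mu_f}^2$.

Suppose $c(z_k)=c_0$. By Lemma 4.1 and the assumption on $\sigma$, the measure $\mu_f$ is absolutely continuous. By Lemma 4.2, it is the restriction of $\mu$ to $\{c<c_0\}$. Hence $rBS_{\mu_f}^2$ equals (5.3), and $\ker_k\Phi_j=\ker_k\Theta$.

Suppose $c(z_k)\ne c_0$. Then one of the functions $e^{\pm2i\theta}$ tends to zero near $z_k$, and both kernels tend to the same coordinate subspace.

By continuity of the kernels and Lemma 3.1, $\Phi=\tilde\Theta$ for every $\tau$. Equation (2.1) now gives $Q=\tilde Q$.

Consequently, along the subsequences of Theorem 5.1, $q_{\rm sol}(\tau_j^l+\cdot,x_j)\to Q^l$. Since $\|q_{\rm sol}\|^2=\sum\|Q^l\|^2$, we have
$$
\Big\|q_{\rm sol}(\cdot,x_j)-\sum_{l\le L}Q^l(\cdot-\tau_j^l)\Big\|^2\to\sum_{l>L}\|Q^l\|^2.
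$$
The second assertion follows from (5.1). ∎

**Remark.** Suppose $z_k$ is simple and no other eigenvalue has the same value of $c$. The proof shows that, near the line $t=(1+c(z_k))x$, the field approaches the $2\pi$ pulse
$$
\frac{8\operatorname{Im}z_k\,\beta_k}{1+|\beta_k|^2},\qquad \beta_k=\gamma(z_k)e^{-2i\theta(z_k)}\prod_{l\ne k}\Big(\frac{z_k-z_l}{z_k-\bar z_l}\Big)^{\operatorname{sgn}(c(z_k)-c(z_l))}.
$$
For a compactly supported input, such as the periodic pump of [8] switched off after a finite time, $a$ is entire and $\sigma=0$. Theorem 5.2 then applies to every line satisfying (1.6).

**Theorem 5.3.** *Let (1.7) hold. Then, for every $\mathcal E_{\rm in}\in L^2(\mathbb R_+)$,*
$$
\lim_{t\to\infty}\int_0^\infty|\mathcal E(t,x)-\mathcal E_{\rm sol}(t,x)|^2\,dx=0.
$$

*Proof.* For a function of $(\tau,x)$, let $\|\cdot\|_t$ be the $L^2(dx)$ norm of its restriction to the half-line $\tau=t-x$, $x>0$. Along this line, $d/dx=\partial_x-\partial_\tau$. By (2.5),
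$$
\|q\|_t^2+\|p\|_t^2\le\|q(\cdot,0)\|^2,\qquad t\in\mathbb R.\tag{5.4}
$$
Hence $\|\varkappa*q\|_t\le\sqrt E\,\|\varkappa\|_{L^1}$ for convolutions in $\tau$. The estimates (5.5) and (5.7) below are proved for $q$. The same proofs apply to $q_N$ with the same constants, because $|B_N|\ge|a_x|$. By Fatou's lemma they also hold for $q_{\rm sol}$.

*Step 1: high frequencies.* Take $z=iY$ with $Y\ge1$, and put $\varkappa_Y=2Ye^{-2Y\tau}1_{\tau>0}$. Then $2Y\varphi_2=\varkappa_Y*(\bar q\varphi_1)$, $|\varphi_1-1|\le C/Y$ and $\|\varphi_2\|_t\le C/Y$. Since $|\Pi_s^\perp\varphi|\le|\varphi_2(s)|+|\varphi_2|$, equation (2.8) gives $\|\varphi_x\|_t\le C/Y$.

Integrating $d|\varphi|^2/dx$ with the help of (2.9), we get
$$
Y\big(1-|\varphi(t,0,iY)|^2\big)\le\|2Y\varphi_2\|_t^2+\|p\|_t^2+C/Y.
$$
We also have
$$
|q\varphi_1|^2=|\partial_\tau\varphi_2|^2+|2Y\varphi_2|^2+2Y\partial_\tau|\varphi_2|^2,
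$$
and, along the line,
$$
\int_0^\infty\partial_\tau|\varphi_2|^2\,dx=|\varphi_2(t,0)|^2+\int_0^\infty\partial_x|\varphi_2|^2\,dx\ge-C/Y^2.
$$
Finally, $\bar q-\varkappa_Y*\bar q$ differs from $\partial_\tau\varphi_2$ by $O(1/Y)$ in $\|\cdot\|_t$. Combining these facts with (5.4) gives
$$
\|\bar q-\varkappa_Y*\bar q\|_t^2\le\|q(\cdot,0)\|^2-Y\big(1-|\varphi(t,0,iY)|^2\big)+C/Y.\tag{5.5}
$$
By (2.3), the right-hand side tends to zero as $t\to\infty$ and then $Y\to\infty$.

Fix $\varepsilon>0$ and put $R=q-q_{\rm sol}$. Choose $Y$ large. Approximate $\varkappa_Y$ in $L^1$ by $\varkappa_0=\int\alpha(\lambda)e^{2i\lambda\tau}d\lambda$ with $\alpha\in C_c^\infty(\mathbb R)$. For all small $y>0$, the kernel $\varkappa=e^{-2y|\tau|}\varkappa_0$ then satisfies
$$
\limsup_{t\to\infty}\|\bar R-\varkappa*\bar R\|_t\le\varepsilon.\tag{5.6}
$$

*Step 2: bounded frequencies.* Let $z=\lambda+iy$, where $\lambda\in\operatorname{supp}\alpha$, and $y\le1$ differs from all $\operatorname{Im}z_k$. Put $\Lambda=e^{-y|\tau|}*|q|$. By (2.1), the functions $w_-=u_2\bar u_1$ and $w_+=v_2\bar v_1$ satisfy
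$$
\partial_\tau w_-=2izw_-+\bar q-|u_2|^2(2\bar q-4yw_-),
$$
$$
\partial_\tau w_+=2i\bar zw_+-\bar q+|v_1|^2(2\bar q-4yw_+).
$$
By (2.2) and $|\varphi|,|\psi|\ge|a|$, we have $|u_2|+|v_1|\le C_y\,e^{-2y|\tau|}*|q|$. Also $\Lambda(\tau')\le e^{y|\tau-\tau'|}\Lambda(\tau)$. Integrating the two equations from $-\infty$ and from $+\infty$, respectively, we obtain
$$
\big|e^{2i\lambda\tau-2y|\tau|}*\bar q\big|\le|w_-+w_+|+C_y\Lambda^2\le|\langle u,v\rangle|+C_y\Lambda^2.
$$
The last step holds because $w_-+w_+$ is an entry of $uu^*+vv^*-I$, whose eigenvalues are $\pm|\langle u,v\rangle|$.

For every $s$ we have $|\langle u,v\rangle|\le|\Pi_s^\perp u|+|\Pi_sv|$. So (2.9) and Lemma 2.1(a) give
$$
\operatorname{Im}\omega\,|\langle u,v\rangle|^2\le\frac d{dx}\log\frac{|\varphi|}{|\chi|}.
$$
For $x\ge x_0$ we have $|a_{x_0}|\le|\varphi|\le1$ and $|a|\le|\chi|\le|a/a_{x_0}|$. By (1.7), $\operatorname{Im}\omega$ has a positive lower bound independent of $y$. Therefore
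$$
\big\|\langle u,v\rangle1_{x>x_0}\big\|_t^2\le C_\alpha\log\frac1{|a_{x_0}(z)|}.
$$

The functions $\lambda\mapsto(\log1/|a_{x_0}(\lambda+iy)|)^{1/2}$ are bounded in $L^2$ and converge a.e. as $y\to0$. Hence they converge in $L^1(\operatorname{supp}\alpha)$. By Theorem 2.3, their limit tends to zero in $L^2$ as $x_0\to\infty$. Choose $x_0$ large and then $y$ small. Integration against $|\alpha|\,d\lambda$ gives, for all $t$,
$$
\big\|\big(|\varkappa*\bar q|-C_\varepsilon\Lambda^2\big)_+1_{x>x_0}\big\|_t\le\varepsilon.\tag{5.7}
$$

*Step 3: conclusion.* The quantity $\delta(t)=\sup_{x>0}|(\varkappa*\bar R)(t-x,x)|$ tends to zero as $t\to\infty$. For large $x$ this follows from Theorem 5.2. For bounded $x$ it follows from $R(\cdot,x)\in L^2$ and $|R(\tau,x)-R(\tau,x')|\le|x-x'|$.

Apply (5.7) to $q$ and to $q_{\rm sol}$, and use $\min(\delta,C\Lambda^2)\le\sqrt{C\delta}\,\Lambda$. We get
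$$
\|\varkappa*\bar R\|_t\le\delta(t)\sqrt{x_0}+2\varepsilon+\sqrt{C_\varepsilon\delta(t)}\,\big(\|\Lambda\|_t+\|\Lambda_{\rm sol}\|_t\big).
$$
The last two norms are at most $2\sqrt E/y$. With (5.6), this gives $\limsup\|R\|_t\le3\varepsilon$. ∎

The last theorem shows that $\mu_\infty$ can be nonzero even when every frequency is absorbed in the linear theory.

**Theorem 5.4.** *For every $\varepsilon>0$ there is a nonzero input $\mathcal E_{\rm in}\in L^2(\mathbb R_+)$ without eigenvalues such that, for every line shape with $n(\{0\})=0$,*
$$
\int_0^\infty|\mathcal E(t,x)|^2\,dt\ge(1-\varepsilon)\int_0^\infty|\mathcal E_{\rm in}(t)|^2\,dt\qquad\text{for all }x>0.
$$

*Proof.* Take a nonzero $q_*\in C_c^\infty(\mathbb R_+)$ with $\|q_*\|_{L^1}<1$ and $\|q_*\|^2<\varepsilon$. Its spectral functions $a_*,b_*$ are entire, and $a_*$ has no zeros in $\mathbb C_+$ by (2.2).

Solve (2.4) with $n=\delta_0$ backwards over a unit distance, starting from $q_*$. Take the result as $\frac12\mathcal E_{\rm in}$. By (2.5), $E\le1+\varepsilon$.

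Theorem 2.3 with $n=\delta_0$ shows that $a$ has no zeros and that $ab_*=a_*bS_{\delta_0}$. Since $b_*$ is entire and not identically zero, $S_{\delta_0}$ divides $a$. Thus $\sigma\ge\delta_0$. If $n(\{0\})=0$, the same theorem gives $\|q(\cdot,x)\|^2=\|\mu_x\|\ge1\ge(1-\varepsilon)E$. ∎

Reversing $x$ amounts to changing the signs of $\rho$ and $\mathcal N$. So this input is the output of a sharp-line amplifier triggered by a weak pulse. Under (1.7), Theorem 5.3 gives $\|\mathcal E(t,\cdot)\|_{L^2}\to0$ for it. At large times its energy is therefore held by the atoms, although almost all of that energy eventually passes every point of the absorber.

## A Appendix. Stationary points of the phase function

For a rough line shape, the set of real stationary points of $\theta$ need not be discrete. The following estimate replaces the usual nondegeneracy assumption.

**Lemma A.1.** *Let $0<c_0<\infty$ and $\vartheta=z-\omega/c_0$. For each compact set $Z\subset\{s\in\mathbb R:c(s)=c_0\}$, there is a function $0\le\Xi\in L^1(\mathbb R)$ such that*
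$$
\log\frac1{|\vartheta'(s+iy)|}\le C+U^{\Xi\,d\lambda}(s+iy),\qquad s\in Z,\quad 0<y\le1.
$$
*Moreover, $\{s\in\mathbb R:c(s)=c_0\}$ has Lebesgue measure zero.*

*Proof.* Let $s\in Z$, and translate so that $s=0$. Then
$$
\vartheta'(z)=-\frac1{4c_0}\int k(z,\xi)\,dn(\xi),\qquad k(z,\xi)=\frac1{(\xi-z)^2}-\frac1{\xi^2}.
$$
By (1.5),
$$
|\vartheta'(iy)|\ge1-\frac{c(iy)}{c_0}=\frac1{4c_0}\int\frac{y^2\,dn(\xi)}{\xi^2(\xi^2+y^2)}>0.
$$
Suppose $|\operatorname{Re}z|\le10\operatorname{Im}z\le100y$. Then $k(z,\xi)=O(\xi^{-2})$ for all $\xi$, and $k(z,\xi)=2z\xi^{-3}+O(y^2\xi^{-4})$ for $|\xi|>300y$. Hence
$$
\Big|k(z,\xi)-\frac z{iy}k(iy,\xi)\Big|\le\frac{Cy^2}{\xi^2(\xi^2+y^2)}.
$$
Thus, with an absolute constant $C$,
$$
|\vartheta'(z)|\le C|\vartheta'(s+iy)|\qquad\text{if }s\in Z,\quad |\operatorname{Re}z-s|\le10\operatorname{Im}z\le100y.\tag{A.1}
$$

For each dyadic interval $I$ meeting $Z$, choose $s_I\in I\cap Z$. Put $z_I=s_I+i|I|$, $m(I)=|\vartheta'(z_I)|$ and
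$$
\Gamma_I=\{\lambda+iy:\ |\lambda-s_I|<2|I|,\ \operatorname{dist}(\lambda,Z)<y<3|I|\}.
$$
Apply (A.1) first at the point of $Z$ nearest to $\lambda$, and then at $s_I$. This gives $|\vartheta'|\le Cm(I)$ in $\Gamma_I$. It also follows from (A.1) that $m(\hat I)\le Cm(I)$ for the parent $\hat I$ of $I$.

Let $\mathcal F(I)$ consist of the maximal dyadic intervals $J\subset I$ which meet $Z$ and satisfy $m(J)\le\varepsilon m(I)$. On the lower boundary of $\Gamma_I$ above these intervals, $|\vartheta'|\le C\varepsilon m(I)$.

Suppose their total length exceeds $|I|/2$. The domains $\Gamma_I$ are uniformly Lipschitz after scaling. By Lavrentiev's theorem [11], harmonic measure at $z_I$ and arc length are $A_\infty$-equivalent, with absolute constants. So this part of the boundary has harmonic measure at least an absolute $\delta>0$. The two-constants theorem gives $1\le C\varepsilon^\delta$. We fix $\varepsilon$ so small that this is false. Then
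$$
\sum_{J\in\mathcal F(I)}|J|\le|I|/2.
$$

Iterate this selection, starting from the finitely many dyadic unit intervals meeting $Z$. The sum $\Xi_0$ of the indicator functions of all selected intervals is integrable. If $I$ lies in exactly $l$ selected intervals, then maximality and the bound for parents give $\log(1/m(I))\le C(1+l)$.

Given $s\in Z$ and $y\le1$, choose $I\ni s$ with $y/2<|I|\le y$. Then $m(I)\le C|\vartheta'(s+iy)|$ by (A.1), and $l\le4U^{\Xi_0d\lambda}(s+iy)$. This proves the estimate, with $\Xi=C\Xi_0$.

Finally, $\vartheta'(s+iy)\to0$ for every $s\in Z$, whereas $U^{\Xi\,d\lambda}$ has finite vertical limits a.e. Hence $Z$ is null, and so is the Borel set $\{c=c_0\}\cap\mathbb R$. ∎

## References

[1] Abeya A., Biondini G., Kovačič G., Prinari B., On Maxwell–Bloch systems with inhomogeneous broadening and one-sided nonzero background, *Comm. Math. Phys.* **405** (2024), 192.

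[2] Ablowitz M.J., Kaup D.J., Newell A.C., Coherent pulse propagation, a dispersive, irreversible phenomenon, *J. Math. Phys.* **15** (1974), 1852–1858.

[3] Alexis M., Mnatsakanyan G., Thiele C., Quantum signal processing and nonlinear Fourier analysis, arXiv:2310.12683.

[4] Armitage D.H., Gardiner S.J., *Classical potential theory*, Springer, London, 2001.

[5] Biondini G., Prinari B., Zhang Z., Local and global well-posedness of the Maxwell–Bloch system of equations with inhomogeneous broadening, arXiv:2407.19770.

[6] Borghese M., Jenkins R., McLaughlin K.D.T.-R., Long time asymptotic behavior of the focusing nonlinear Schrödinger equation, *Ann. Inst. H. Poincaré C* **35** (2018), 887–920.

[7] Faddeev L.D., Takhtajan L.A., *Hamiltonian methods in the theory of solitons*, Springer, Berlin, 1987.

[8] Filipkovska M., Initial-boundary value problem for the Maxwell–Bloch equations with an arbitrary inhomogeneous broadening and periodic boundary function, *SIGMA* **19** (2023), 096, arXiv:2212.04524.

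[9] Filipkovska M.S., Kotlyarov V.P., Propagation of electric field generated by periodic pumping in a stable medium of two-level atoms of the Maxwell–Bloch model, *J. Math. Phys.* **61** (2020), 123502.

[10] Gabitov I.R., Zakharov V.E., Mikhailov A.V., Maxwell–Bloch equation and the inverse scattering method, *Theoret. and Math. Phys.* **63** (1985), 328–343.

[11] Garnett J.B., Marshall D.E., *Harmonic measure*, Cambridge University Press, 2005.

[12] Jimbo M., Miwa T., Ueno K., Monodromy preserving deformation of linear ordinary differential equations with rational coefficients. I, *Phys. D* **2** (1981), 306–352.

[13] Kaup D.J., Coherent pulse propagation: a comparison of the complete solution with the McCall–Hahn theory and others, *Phys. Rev. A* **16** (1977), 704–719.

[14] Killip R., Visan M., Orbital stability of KdV multisolitons in $H^{-1}$, arXiv:2009.06746.

[15] Koch H., Tataru D., Multisolitons for the cubic NLS in 1-d and their stability, arXiv:2008.13352.

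[16] Kotlyarov V., Minakov O., Maxwell–Bloch equations without spectral broadening: the long-time asymptotics of an input pulse in a long two-level laser amplifier, arXiv:2210.01175.

[17] Lamb G.L., Jr., Analytical descriptions of ultrashort optical pulse propagation in a resonant medium, *Rev. Modern Phys.* **43** (1971), 99–124.

[18] Li S., On zero-background solitons of the sharp-line Maxwell–Bloch equations, arXiv:2402.02166.

[19] Li S., Miller P.D., On the Maxwell–Bloch system in the sharp-line limit without solitons, arXiv:2105.13293.

[20] McCall S.L., Hahn E.L., Self-induced transparency, *Phys. Rev.* **183** (1969), 457–485.

[21] Remling C., The absolutely continuous spectrum of Jacobi matrices, *Ann. of Math.* **174** (2011), 125–171.

[22] Simon B., Wolff T., Singular continuous spectrum under rank one perturbations and localization for random Hamiltonians, *Comm. Pure Appl. Math.* **39** (1986), 75–90.

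[23] Zhou X., Direct and inverse scattering transforms with arbitrary spectral singularities, *Comm. Pure Appl. Math.* **42** (1989), 895–938.
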